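\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Generic blowup for critical gKdV]{Generic blowup in the energy space for the mass critical generalized KdV equation}
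\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the generic singular behavior of $H^1$ solutions of
$\partial_tu+\partial_x(\partial_x^2u+u^5)=0$ whose mass is at most slightly above that of the ground state. No decay is assumed. For a residual set of initial data, either the solution blows up in finite time, at a finite point, with
\[
\|\partial_xu(t)\|_{L^2}\sim c\,(T-t)^{-2/5},
\]
or it is global, has positive energy, and its gradient returns infinitely often to a size controlled by the energy. In particular, the rate $2/5$ occurs on an open and dense set of negative energy data. All other singular regimes together form a meager set. They include blowup in infinite time and the rate $(T-t)^{-1}$, which is the stable one for well localized perturbations of the soliton.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and main result}
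This article concerns real solutions of the mass critical generalized Korteweg--de Vries equation (gKdV)
\begin{equation}\label{gkdv}
\partial_tu+\partial_x(\partial_x^2u+u^5)=0,\qquad x\in\R .
\end{equation}
The flow preserves
\[
M(u)=\int u^2,\qquad E(u)=\frac12\int u_x^2-\frac16\int u^6 .
\]
It commutes with translations, with $u\mapsto-u$ and with the scaling $u\mapsto\lambda^{1/2}u(\lambda^3t,\lambda x)$, and it is reversed by $(t,x)\mapsto(-t,-x)$. By \cite{KPV,KPV2}, each $u_0\in H^1(\R)$ generates a maximal solution on an interval $[0,T)$, and $\|u_x(t)\|_{L^2}\to\infty$ as $t\uparrow T$ if $T<\infty$. For $t<T$, the flow at time $t$ is a homeomorphism from a neighborhood of $u_0$ onto an open subset of $H^1$. It also preserves $H^\infty$.

The ground state $Q(x)=(3\sech^2(2x))^{1/4}$ solves $Q''+Q^5=Q$ and gives the soliton $Q(x-t)$. Solutions with $M(u_0)<M(Q)$ are global \cite{Wei}. For a small $\alpha>0$, we work in the open set
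\[
\cM=\{u_0\in H^1\setminus\{0\}:\ M(u_0)<M(Q)+\alpha^2\}.
\]
The following is known about singularities in $\cM$.
\begin{itemize}
\item Negative energy solutions blow up in finite or infinite time \cite{Me01}, with $Q$ as profile \cite{MM02a}. The blow-up time is finite if the data decay on the right \cite{MM02b}.
\item Let $\mathcal A$ be the set of data $Q+\e_0$ with $\e_0$ small in $H^1$ and $\int_{x>0}x^{10}\e_0^2<1$. A solution with data in $\mathcal A$ leaves the vicinity of the solitons, converges locally to a soliton, or blows up at the rate $(T-t)^{-1}$ while traveling to infinity \cite{MMR1,MMNR}. The last behavior is open \emph{relative to $\mathcal A$}, and it is usually called the stable blowup.
\item Tails placed ahead of the soliton produce many other regimes. They give all rates $(T-t)^{-\nu}$ with $\nu>\frac12$ \cite{MMR3,Man} (see \cite{Boz} for an account of Manatova's work on $\nu=\frac12$), blowup in infinite time \cite{MMR3}, and flattening solitons \cite{MP20}.
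\item Martel and Pilod constructed solutions that blow up at a finite point, with $\nu=\frac25$ in \cite{MP24} and with any $\nu\in(\frac37,\frac12)$ in \cite{MP26}. These solutions are obtained by compactness, and their stability was left open.
\end{itemize}
These works show what can happen in the energy space. They do not say what happens for a typical element of that space. For the mass critical Schr\"odinger equation, the log-log regime is open in $H^1$ and contains the negative energy solutions with mass close to the threshold \cite{MR,Ra}. For \eqref{gkdv}, the set $\mathcal A$ has empty interior, and the generic behavior has remained unknown even for negative energy.

We show that the generic singularity is the one with the isolated exponent $\frac25$. Let $\cB$ be the set of $u_0\in\cM$ such that $T<\infty$ and $(T-t)^{2/5}\|u_x(t)\|_{L^2}$ has a finite positive limit as $t\uparrow T$.

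\begin{theorem}\label{th:1}
There exists $\alpha>0$ such that, for all $u_0\in\cM$ outside a meager subset of $H^1$, one of the following holds.
\begin{itemize}
\item[(a)] $u_0\in\cB$.
\item[(b)] $T=\infty$, $E(u_0)>0$ and $\liminf_{t\to\infty}\|u_x(t)\|_{L^2}^2\le4\alpha^{-2}E(u_0)$.
\end{itemize}
The set $\cB$ is open in $H^1$. If $u_0\in\cB$ then, up to replacing $u$ by $-u$, there are $X\in\R$ and $\kappa>0$ such that
\[
u(t,x)=\frac1{\lambda^{1/2}(t)}(Q+\e)\Big(t,\frac{x-\sigma(t)}{\lambda(t)}\Big),\qquad
\lambda(t)\sim\Big(\frac{10\kappa}{\int Q}(T-t)\Big)^{2/5},
\]
where $\sigma(t)\to X$, $\|\e_y(t)\|_{L^2}\to0$ and $u(t,X)\to-\kappa$ as $t\uparrow T$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] The set $\cB$ contains an open and dense subset of $\{u_0\in\cM:E(u_0)<0\}$.
\item[(ii)] The data in $\cM\setminus\cB$ for which $\|u_x(t)\|_{L^2}\to\infty$, in finite or infinite time, form a meager set.
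\item[(iii)] There is $\delta>0$ such that the data outside $\cB$ whose solutions satisfy
\[
\inf_{\lambda>0,\ \sigma\in\R}\|\lambda^{1/2}u(t,\lambda\cdot+\sigma)-Q\|_{H^1}\le\delta\quad\text{for all }t\in[0,T)
\]
form a nowhere dense set.
\end{itemize}
\end{corollary}

Thus no blow-up rate other than $\frac25$ can hold on a nonempty open subset of $\cM$. This applies to the rate $(T-t)^{-1}$ and to the rates of \cite{MMR3,Man,MP26}. In particular, it answers negatively, for the $H^1$ topology, the stability question raised in \cite[Section 1.3]{MP26}.

\begin{remark}
By (i), every negative energy element of $\mathcal A\cap\cM$ is an $H^1$ limit of smooth compactly supported data that blow up at a finite point. This is compatible with \cite{MMR1}, because the approximating data leave $\mathcal A$.
\end{remark}

\begin{remark}
Genericity is meant in the sense of Baire, and we prove no measure theoretic statement. We also do not describe case (b) further. It contains the solutions expected to scatter, but also the flattening solitons of \cite{MP20}, and we do not decide whether the latter are exceptional.
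\end{remark}

\subsection*{Notation}
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\R)$, and we set
\[
\Lambda v=\tfrac12v+yv_y,\quad \cL v=-v_{yy}+v-5Q^4v,\quad m_0=\tfrac14\textstyle\int Q,\quad
\|v\|_\loc^2=\int(v_y^2+v^2)e^{-|y|/2}.
\]
Primes on weights denote space derivatives. Unless otherwise stated, the constants $c$, $C$ and those implicit in $\lesssim$ and $\approx$ are universal. The number $\alpha$ is chosen last.

\subsection{Strategy of the proof}
The formal analysis of \cite{MMR3,MP20,MP24} suggests that $h=\lambda^{1/2}$, viewed as a function of the position $\sigma$, obeys
\begin{equation}\label{formal}
\frac{dh}{d\sigma}\approx\frac{f}{2m_0}-\frac{\Gamma h^3}{2m_0^2}.
\end{equation}
Here $f$ is the value of the solution just ahead of the soliton and $-\Gamma$ is the energy of the soliton. The rate $\frac25$ corresponds to a transversal zero of $h$. We must show that escape to infinity and tangential zeros are both exceptional.

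\smallskip\noindent(i) \emph{The law of $h$.} In Sections~\ref{S:3} and~\ref{S:4}, we prove a form of \eqref{formal} for arbitrary $H^1$ data. We use the monotonicity and virial arguments of \cite{Kato,MM00,Me01}, a functional modeled on that of \cite{MMR1}, and the odd profile introduced in \cite{MP24}.

\smallskip\noindent(ii) \emph{Stopping the soliton.} The quantity $\Gamma$ is almost nondecreasing. A soliton that crosses a suitable small oscillating tail would force $\Gamma$ to oscillate too much. Hence it cannot cross (Section~\ref{S:5}).

\smallskip\noindent(iii) \emph{Removing flat zeros.} We add a small wave train of very high frequency. Ahead of the soliton, the nonlinear part of the flow is smoother than the linear part. This forces $f$ to vanish at most to finite order at the blow-up point (Section~\ref{S:6}).

\smallskip\noindent(iv) \emph{Removing tangential zeros.} Shortly before the blow-up time, we add a small negative bump around the blow-up point, which makes the zero transversal. We then solve backwards, as in \cite{Me90,RS}. In the rescaled time, the bump leaves the soliton at a fixed exponential rate, whereas the instability of the soliton is much weaker. So the initial data hardly change (Section~\ref{S:7}).

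\section{Decomposition around the soliton}\label{S:2}
\subsection{Linearized operator}
\begin{lemma}\label{le:L}
\begin{itemize}
\item[(i)] $\cL Q'=0$, $\cL\Lambda Q=-2Q$, $(Q,\Lambda Q)=0$ and $(Q',y\Lambda Q)=\|\Lambda Q\|^2$.
\item[(ii)] For $v\in H^1$, both $(\cL v,v)$ and $\int(3v_y^2+v^2-5Q^4v^2+20yQ'Q^3v^2)$ are at least
\[
c\|v\|_{H^1}^2-C\big[(v,Q)^2+(v,\Lambda Q)^2+(v,y\Lambda Q)^2\big].
\]
\item[(iii)] There are smooth bounded functions $A$ and $P$, orthogonal to $\Lambda Q$ and $y\Lambda Q$, whose derivatives of all positive orders are $O(e^{-3|y|/4})$, such that
\begin{align*}
&(\cL A)'\in-m_0^{-1}\Lambda Q+\R Q',&&A(+\infty)=1,&&(A,Q)=0,\\
&(\cL P)'\in\Lambda Q+\R Q',&&P(+\infty)=0,&&(P,Q)=m_0^2 .
\end{align*}
\end{itemize}
\end{lemma}
For (i) and the first bound in (ii), see \cite[Lemma 2.1]{MMR1}. The second bound is \cite[Proposition 4]{MM00}, in the form used in \cite[Lemma 3.4]{MMR1}. For (iii), take the functions $-A_1/m_0$ and $P$ of \cite[Lemma 2.2]{MP24} and add multiples of $\Lambda Q$ and $Q'$.

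We fix a small universal constant $\delta_0>0$. Let $\phi(s,y)>0$ be a weight with $\frac14\le\phi(s,0)\le1$ and $|\partial_y^j\phi|\le\delta_0\phi$ for $j=1,2,3$. Set
\[
\|z\|_j^2=\sum_{i\le j}\int(\partial_y^iz)^2\phi,\qquad
\cQ(z,\tilde z)=\int(z_y\tilde z_y+z\tilde z-5Q^4z\tilde z)\phi,\qquad\cQ(z)=\cQ(z,z).
\]
\begin{lemma}\label{le:Q}
One has $|\cQ(z,R)|\lesssim\|z\|_2\|R\|_0$ and $\|z\sqrt\phi\|_{L^\infty}\lesssim\|z\|_1$. If $z\perp\Lambda Q,y\Lambda Q$, then $\cQ(z)\ge c\|z\|_1^2-C(z,Q)^2$. If $z_s=(\cL z)_y+\mu yz_y+R$ with $\mu=\mu(s)$, then
\begin{align}
\frac{d}{ds}\cQ(z)={}&-\int(3z_{yy}^2+4z_y^2+z^2)\phi'+\int(z_y^2+z^2-5Q^4z^2)(\phi_s-\mu y\phi')+2\cQ(z,R)\nonumber\\
&+O\Big(\int(z_y^2+z^2)\big(|\phi'''|+Q|\phi'|+Q|\phi''|+|\mu|\phi\big)\Big).\label{dQ}
\end{align}
\end{lemma}
\begin{proof}
The first two bounds follow from integration by parts and Sobolev's inequality. For the third, apply Lemma~\ref{le:L}(ii) to $z\sqrt\phi$. With $v=\cL z$, one has
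\[
2\cQ(z,v_y)=-\int\phi'v^2+2\int v(\phi'z_{yy}+\phi''z_y).
\]
Expanding $v$ and integrating by parts, also in $\cQ(z,yz_y)$, gives \eqref{dQ}.
\end{proof}

\subsection{Modulation}
Let $u$ be a solution with data in $\cM$ such that $E(u)\le\alpha^2\|u_x(t)\|^2$ on some interval. We use the variational characterization of $Q$ and the implicit function theorem, as in \cite{Me01,MM02a}. Possibly after replacing $u$ by $-u$, there are $C^1$ functions $\lambda>0$ and $\sigma$ such that
\[
\e(t,y)=\lambda^{1/2}u(t,\lambda y+\sigma)-Q(y)
\]
is small in $H^1$ and orthogonal to $\Lambda Q$ and $y\Lambda Q$. The parameters are locally unique and depend continuously on $u(t)$. An $L^2$ perturbation of size $o(1)$ changes them by $o(\lambda)$. Set
\[
\frac{ds}{dt}=\frac1{\lambda^3},\quad\mu_1=\frac{\lambda_s}\lambda,\quad\mu_2=\frac{\sigma_s}\lambda-1,\quad p=(\e,Q),\quad N=\|\e\|_\loc,\quad e=\frac{\e_y^2}2-\frac{\e^6}6 .
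\]
The conservation laws read
\begin{equation}\label{cons}
2p+\|\e\|^2=M(u)-M(Q),\qquad p+\lambda^2E(u)=\int e+O(N^2).
\end{equation}
The sharp Gagliardo--Nirenberg inequality \cite{Wei} gives $M(u)\ge M(Q)-C\alpha^2$. Expand $M+2\lambda^2E$ to second order and use Lemma~\ref{le:L}(ii). This yields
\begin{equation}\label{small}
\|\e\|_{H^1}^2+|p|+\lambda^2|E(u)|\lesssim\alpha^2,\qquad\lambda\|u_x\|\approx1 .
\end{equation}
We use two forms of the equation of $\e$:
\begin{gather}
\e_s=(\cL\e)_y+\mu_1\Lambda(Q+\e)+\mu_2(Q+\e)_y-\mathcal N_y,\qquad\mathcal N=(Q+\e)^5-Q^5-5Q^4\e,\label{eq1}\\
\e_s+(\e_{yy}+\e^5)_y=\mu_1\Lambda\e+(1+\mu_2)\e_y+S,\label{eq2}
\end{gather}
where $S=\mu_1\Lambda Q+\mu_2Q'-((Q+\e)^5-Q^5-\e^5)_y$. Pairing \eqref{eq1} with $\Lambda Q$, $y\Lambda Q$ and $Q$ gives
\begin{equation}\label{mod}
|\mu_1|+|\mu_2|\lesssim N,\qquad|p_s|\lesssim N^2,\qquad|S|\lesssim e^{-3|y|/4}(N+|\e|+|\e_y|).
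\end{equation}
In particular $\sigma$ is increasing, and it can serve as a time variable.

\begin{definition}
A solution with data in $\cM$ is \emph{normalized on $[0,t^*)$} if
\[
E(u)<1,\qquad\|u_x(0)\|<2/\alpha,\qquad\|u_x(t)\|>1/\alpha\quad\text{on }[0,t^*).
\]
It is \emph{normalized} if this holds with $t^*=T$.
\end{definition}
For such solutions, the decomposition exists, $\lambda\lesssim\alpha$, $\lambda(0)\approx\alpha$ and $|E(u)|\lesssim1$. We take $s(0)=0$ and set
\[
h=\lambda^{1/2},\qquad\beta=10^{-3},\qquad Y=\lambda^{-\beta},\qquad\ell=\lambda Y^2 .
\]
We call $t$ a \emph{record time} if $h(t)=\min_{[0,t]}h$.

\section{Energy estimates}\label{S:3}
\begin{proposition}\label{pr:law}
Let $u$ be normalized on $[0,t^*)$. There is a real number $f(t)$, depending continuously on $u(t)\in H^1$, such that on $[0,t^*)$
\begin{gather}
N^2+\|\e_y\|^4\lesssim\lambda,\qquad|h_\sigma|+|f|\lesssim1,\label{A1}\\
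\int_{x\ge\sigma+\ell}u_x^2\lesssim1,\qquad|f-u(t,\sigma+\ell)|\lesssim\ell^{1/2},\label{A2}\\
h_\sigma\le\frac f{2m_0}+Ch^{9/10}.\label{A3}
\end{gather}
At record times, one also has
\begin{equation}\label{A4}
h_\sigma\ge\frac f{2m_0}-C\big(1+\sigma(t)-\sigma(0)\big)h^{9/10}.
\end{equation}
\end{proposition}
We argue with $H^\infty$ solutions. The bounds \eqref{A1}--\eqref{A3}, \eqref{mu1b} and \eqref{bsharp} pass to $H^1$ solutions by continuous dependence, and \eqref{A4} follows from the last two.

\subsection{Weights and bootstrap assumptions}
Let $\psi(r)=(1+e^{-r})^{-1}$ and
\[
\chi_\pm=\psi(\pm y/Y-Y),\qquad\omega_\pm=|\chi_\pm'|,\qquad\phi=\psi(y/Y^2)(1-\chi_+).
\]
Thus $\omega_\pm$ is a probability density centered at $\pm Y^2$, of width $Y$. The following facts are elementary:
\begin{equation}\label{wts}
\begin{gathered}
|\omega_\pm^{(j)}|\lesssim Y^{-j}\omega_\pm,\qquad|\phi^{(j)}|\lesssim Y^{-j}\phi,\qquad\chi_\pm^2/\omega_\pm=Ye^{\pm y/Y-Y},\\
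\phi'\ge\tfrac14Y^{-2}\phi-2\omega_+,\qquad|\phi'|\lesssim Y^{-2}\phi+\omega_+,\qquad|\phi''|+|\phi'''|\lesssim Y^{-4}\phi+\omega_+,\\
\omega_-+(1-\chi_+-\chi_-)\lesssim\phi,\qquad\textstyle\int\phi\lesssim Y^2,\qquad|\phi-\tfrac12|+|\phi'|\lesssim Y^{-2}e^{|y|/4},\\
|\partial_s\chi_\pm|\lesssim N(Y^2+|y|)\omega_\pm,\qquad|\phi_s|\lesssim N(Y^2+|y|)\phi .
\end{gathered}
\end{equation}
In this section, $\|\cdot\|_j$ and $\cQ$ refer to this weight $\phi$. Define
\[
a_\pm=\int\e\,\omega_\pm,\qquad\cP_\pm=\int e\chi_\pm,\qquad F_\pm=\int(\e_{yy}^2+\e_y^2)\omega_\pm,
\]
\[
a=a_+,\quad f=\frac ah,\quad b=\frac p{m_0^2},\quad z=\e-aA-bP,\quad\gamma=|a|+|b|,\quad D=\gamma^2+\|z\|_1^2 .
\]
Then $z\perp Q,\Lambda Q,y\Lambda Q$ and $N^2\lesssim D$. We will use the Poincar\'e inequality
\begin{equation}\label{poinc}
\int(\e-a_\pm)^2\omega_\pm\lesssim Y^2\int\e_y^2\omega_\pm .
\end{equation}
For any monotone weight $\chi\ge0$, integrating $(\e^2)_y$ on the side where $\chi$ is larger gives
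\begin{equation}\label{GN}
\chi\e^4\le4\|\e\|^2\int\e_y^2\chi,\qquad\text{and so}\qquad\int e\chi\approx\int\e_y^2\chi\approx\int|e|\chi .
\end{equation}

We work under the bootstrap assumptions
\begin{equation}\label{BS}
\|\e\|_{L^\infty}+\|\e_y\|\le\lambda^{1/10}=Y^{-100},\qquad\cP_+\le\alpha^{-\beta}\lambda^2,\qquad|b|\le Yh .
\end{equation}
They hold strictly at $t=0$ by \eqref{small}, and they imply $N+\gamma\lesssim Y^{-100}$ and $D^{1/2}\lesssim Y^{-99}$. By \eqref{poinc}, Sobolev's inequality on $|y-Y^2|\le Y$, and \eqref{GN},
\begin{equation}\label{abound}
|a-\e(Y^2)|^2\lesssim Y\cP_+,\qquad|\e(Y^2)|^4\lesssim\alpha^2\cP_+,\qquad\text{hence}\qquad|a|\le h .
\end{equation}
Finally, let $g\ge0$ have uniformly bounded integrals on unit intervals, and let $\varphi\in\{\omega_\pm,\phi\}$. Then
\begin{equation}\label{tail}
N\int(Y^2+|y|)g\varphi\lesssim Y^{-40}\int g\varphi+\lambda^{100}N^2 .
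\end{equation}
Indeed, split the integral at $|y|=Y^3+N^{-1/2}$, and use $\varphi\lesssim e^{-|y|/Y^2}$ in the outer region.

\subsection{Incoming and outgoing fluxes}
For a weight $\chi$, put $\dot\chi=\chi_s-(\mu_1y+\mu_2)\chi'$. From \eqref{eq2} we obtain Kato's identities
\begin{align}
\frac d{ds}\int\e^2\chi={}&-\int\big(3\e_y^2+\e^2-\tfrac53\e^6\big)\chi'+\int\e^2(\chi'''+\dot\chi)+2\int S\e\chi,\label{K1}\\
\Big(\frac d{ds}-2\mu_1\Big)\int e\chi={}&-\int\big(\tfrac12(\e_{yy}+\e^5)^2+\e_{yy}^2-5\e^4\e_y^2+e\big)\chi'+\frac12\int\e_y^2\chi'''\nonumber\\
&+\int e\dot\chi-\int S\big((\e_y\chi)_y+\e^5\chi\big).\label{K2}
\end{align}
Take $\chi=\chi_\pm$. The terms with $\dot\chi$ are handled by \eqref{tail}. By \eqref{mod} and \eqref{wts}, the terms with $S$ are $O(e^{-Y/3}N(N+F_\pm^{1/2}))$. By \eqref{poinc} and \eqref{BS}, we have $\int\e^6\omega_\pm\lesssim a_\pm^6+Y^{-300}F_\pm$. Therefore
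\begin{gather}
\frac d{ds}\int\e^2\chi_++\frac12\int\e^2\omega_+\lesssim\lambda^{100}D,\label{F1}\\
\tfrac14F_\pm-C(a_\pm^6+\lambda^{100}D)\le\mp\Big(\frac d{ds}-2\mu_1\Big)\cP_\pm\le C(F_\pm+a_\pm^6+\lambda^{100}D).\label{F2}
\end{gather}
Next, pair \eqref{eq2} with $\omega_+$ and use $\int\e\,\partial_s\omega_+=-\int\e_y\partial_s\chi_+$. This gives
\begin{equation}\label{as}
|a_s|\lesssim F_+^{1/2}+N|a|+\lambda^{60}N .
\end{equation}

\subsection{The energy-virial functional}
Let $\Xi=aA+bP$. By \eqref{eq1} and Lemma~\ref{le:L}(iii),
\[
z_s=(\cL z)_y+\mu_1yz_y+\tilde\mu_1\Lambda Q+\tilde\mu_2Q'+R_0,\qquad\tilde\mu_1=\mu_1-\frac a{m_0}+b,
\]
for some $\tilde\mu_2(s)$, where
\[
R_0=-a_sA-b_sP+\mu_1\Lambda\Xi+\mu_2\Xi_y+\tfrac12\mu_1z+\mu_2z_y-\mathcal N_y .
\]
Pairing \eqref{eq1} with $\Lambda Q$ and $y\Lambda Q$, we find
\begin{equation}\label{mu1}
|\tilde\mu_1|+|\tilde\mu_2|\lesssim\|z\|_\loc+N^2 .
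\end{equation}
Since $|\mathcal N_y|\lesssim Q\e^2+|\e\e_y|$, the bounds \eqref{mod}, \eqref{BS} and \eqref{as} give
\[
r:=\|R_0\|_0+N^2\lesssim Y\big(F_+^{1/2}+\gamma^2+\lambda^{50}\gamma\big)+Y^{-90}\|z\|_1 .
\]
The functions $1-A$ and $P$ decay exponentially at $+\infty$. So \eqref{poinc} gives
\[
\mathcal I:=\int(z_{yy}^2+z_y^2+z^2)\omega_+\lesssim Y^2F_++\lambda^{100}\gamma^2 .
\]
By Lemma~\ref{le:L}(i), $(z,Q)=0$ and \eqref{wts}, both $\cQ(z,\Lambda Q)$ and $\cQ(z,Q')$ are $O(Y^{-2}\|z\|_\loc)$. Hence \eqref{dQ}, \eqref{wts} and \eqref{tail} yield
\begin{equation}\label{en}
\frac d{ds}\cQ(z)+cY^{-2}\|z\|_2^2\lesssim Y^{-2}\|z\|_\loc^2+\mathcal I+r\|z\|_2+\lambda^{100}D .
\end{equation}

Let $\zeta=B\tanh(y/B)$. For large $B$, Lemma~\ref{le:L}(ii) applied to $z\sech(y/B)$ gives
\[
-2\int z\zeta(\cL z)_y=\int(3z_y^2+z^2-5Q^4z^2)\zeta'+20\int Q^3Q'\zeta z^2-\int z^2\zeta'''\ge c\|z\|_\loc^2 .
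\]
Since $yQ'=\Lambda Q-\frac12Q$, orthogonality gives $|(z,\zeta\Lambda Q)|+|(z,\zeta Q')|\lesssim B^{-2}\|z\|_\loc$. We fix $B$ so large that the modulation terms are absorbed, using \eqref{mu1}. Now replace $\frac12\zeta$ by $\zeta\phi$. By \eqref{wts}, this costs $O(Y^{-2}\|z\|_1^2+\mathcal I)$. Thus
\begin{equation}\label{vir}
\frac d{ds}\int z^2\zeta\phi+c\|z\|_\loc^2\lesssim Y^{-2}\|z\|_1^2+\mathcal I+r\|z\|_2+\lambda^{100}D .
\end{equation}
Set $\cH=Y^2\cQ(z)+C_1\int z^2\zeta\phi$, with $C_1$ a large constant. By Lemma~\ref{le:Q}, \eqref{en} and \eqref{vir},
\begin{equation}\label{H}
\cH\approx Y^2\|z\|_1^2,\qquad\cH_s+c\|z\|_2^2\lesssim Y^6(F_++\gamma^4)+\lambda^{90}\gamma^2 .
\end{equation}

\subsection{Proof of Proposition~\ref{pr:law}}
Set $\hat p=\cP_-+\cP_+-\lambda^2E(u)$. By \eqref{wts}, we have $\int|e|(1-\chi_+-\chi_-)\lesssim D$, $F_-\lesssim\|z\|_2^2+\lambda^{100}\gamma^2$ and $a_-^2\lesssim D$. So \eqref{cons} and \eqref{F2} give
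\begin{equation}\label{phat}
\hat p=m_0^2b+O(D),\qquad|\hat p_s-2\mu_1\hat p|\lesssim\|z\|_2^2+F_++\gamma^6+\lambda^{100}\gamma^2 .
\end{equation}
Together with \eqref{mu1}, this implies
\begin{equation}\label{b2}
\hat p_s\le-m_0^2b^2+C(a^2+\|z\|_2^2+F_+).
\end{equation}

\smallskip\noindent\emph{Integrated bounds.} Let $\mathcal K=\int\e^2\chi_++\lambda^{-2}\cP_+$. On $[s_1,s_2]$, we integrate four inequalities in turn.
\begin{itemize}
\item \eqref{F1} controls $\iint\e^2\omega_+$, and hence $\int a^2$.
\item \eqref{F2} for $\cP_+$, divided by $\lambda^2$, controls $\int\lambda^{-2}F_+$. Here we use $\lambda^{-2}a^6\le a^2$.
\item \eqref{H} controls $\int\|z\|_2^2$. Here we use $Y^6\gamma^4\lesssim\alpha^{1/10}D$.
\item \eqref{b2} controls $\int b^2$.
\end{itemize}
The remaining errors are $O(\alpha^{1/10}\int D)$ and are absorbed. Since $\cH+|\hat p|\lesssim D^{1/2}$, we obtain
\begin{equation}\label{int}
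\frac{\cP_+}{\lambda^2}(s_2)+\int_{s_1}^{s_2}\Big(D+\frac{F_+}{\lambda^2}+\int\e^2\omega_+\Big)ds\lesssim\mathcal K(s_1)+D^{1/2}(s_1)+D^{1/2}(s_2).
\end{equation}
For $s_1=0$, the right-hand side is $O(1)$. Thus $\cP_+\lesssim\lambda^2$, which improves the second bound in \eqref{BS}. With \eqref{abound}, it also gives \eqref{A2}.

\smallskip\noindent\emph{Pointwise bounds.} By \eqref{H} and $\gamma\lesssim Yh$, the function $q=Y^{-12}\lambda^{-2}\cH$ satisfies
\[
q_s+cY^{-2}q\lesssim\lambda^{-2}F_++Y^{-2},\qquad q(0)\lesssim1 .
\]
So $q\lesssim1$ by \eqref{int}. Hence $\|z\|_1\lesssim Y^5\lambda$, $D\lesssim Y^2\lambda$ and
\begin{equation}\label{mu1b}
\mu_1=\frac a{m_0}-b+O(Y^5\lambda).
\end{equation}
Let $\cR=\hat p+C_2\cH+Y^7\cP_+$, with $C_2$ a large constant. By \eqref{phat}, \eqref{H} and \eqref{F2},
\begin{equation}\label{R}
\cR=m_0^2b+O(Y^2\lambda),\qquad\cR_s\le2\mu_1\cR+CY^{10}\lambda^2,\qquad\cR(0)\lesssim(Y^7\lambda^2)(0).
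\end{equation}
Suppose that $\cR=(m_0+2m_0^2)h$ at some time. Then $\mu_1\le-h$ by \eqref{abound} and \eqref{mu1b}, so
\[
(\cR/h)_s\le h^{-1}\big(\tfrac32\mu_1\cR+CY^{10}\lambda^2\big)<0 .
\]
Therefore $\cR\lesssim h$ at all times, and $b\lesssim h$. In the other direction, \eqref{cons} gives
\begin{equation}\label{blow}
b\ge-C(\lambda^2+D)\ge-CY^2\lambda .
\end{equation}
Thus $|b|\lesssim h$ and $D\lesssim\lambda$. Using \eqref{cons} again, $\|\e_y\|^2\lesssim h$, and so $\|\e\|_{L^\infty}\lesssim\lambda^{1/8}$. This closes \eqref{BS}.

We have $h_\sigma=\mu_1/(2h(1+\mu_2))$. So \eqref{A1} holds, and \eqref{A3} follows from \eqref{mu1b} and \eqref{blow}. Finally, let $\underline\lambda=\min_{[0,t]}\lambda$. Integrate the inequality for $\cR/\lambda^2$ given by \eqref{R}, and use $s\lesssim(\sigma-\sigma(0))/\underline\lambda$. This gives
\begin{equation}\label{bsharp}
b\lesssim Y^2\lambda+\lambda^2\underline\lambda^{-1-10\beta}(1+\sigma-\sigma(0)).
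\end{equation}
At a record time $\underline\lambda=\lambda$, and \eqref{A4} follows.\qed

\subsection{Almost monotonicity of the energy of the soliton}
\begin{lemma}\label{le:G}
Let $u$ be normalized, with $u_0\in C_c^\infty$ and $|\sigma(0)|\le1$. Set $\Gamma=\lambda^{-2}\cP_--E(u)$. Then
\begin{gather}
p=\lambda^2\Gamma+\cP_++O(D),\qquad\Gamma_s\ge-CD,\qquad\int D\,ds\lesssim1,\label{G1}\\
\int\lambda^{-2}\cP_+\,d\sigma\lesssim1+\int x_+(u_0')^2,\label{G2}\\
\int_{\sigma\ge L}D\,ds\lesssim\frac1L\Big(1+\int x_+\big(u_0^2+(u_0')^2\big)\Big)\quad\text{for }L\ge4 .\label{G3}
\end{gather}
\end{lemma}
\begin{proof}
The bounds \eqref{G1} follow from \eqref{phat}, \eqref{F2}, $a_-^2\lesssim D\lesssim\lambda$ and \eqref{int}.

Next, use \eqref{K1} and \eqref{K2} with $\chi=\lambda Y\log(1+e^{y/Y-Y})$. All weighted norms are finite by \cite{Kato}. This weight satisfies
\[
\chi'=\lambda\chi_+,\qquad|\chi'''|\le Y^{-2}\chi',\qquad\chi^2/\omega_+\lesssim Y^3e^{3|y|/Y-Y},
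\]
\[
|\dot\chi|\lesssim NY^2\chi'+\lambda YN(Y^2+|y|)\omega_+ .
\]
Estimating as for \eqref{F1} and \eqref{F2}, and using \eqref{GN}, we get
\begin{align*}
\frac d{ds}\int\e^2\chi+c\lambda\int\e^2\chi_+&\lesssim\int\e^2\omega_++D,\\
\frac d{ds}\Big(\lambda^{-2}\int e\chi\Big)+c\lambda^{-1}\cP_+&\lesssim\lambda^{-2}F_++D .
\end{align*}
The right-hand sides have integral $O(1)$ by \eqref{int}. Moreover $\int e\chi\ge0$, $\chi\le1+(x-\sigma)_+$ and $d\sigma\approx\lambda\,ds$. This proves \eqref{G2}. It also proves $\int\mathcal K\,d\sigma\lesssim W$, where $W$ is the expression in parentheses in \eqref{G3}.

The variable $s$ ranges over $[0,\infty)$. Otherwise $\lambda$ would stay bounded below by \eqref{mod}, while $T$ would be finite. Let $I(s)=\int_s^\infty D$. In \eqref{int}, let $s_2\to\infty$ along a sequence on which $D\to0$. This gives $I\lesssim\mathcal K+D^{1/2}$. Also $D\le-dI/d\sigma$.

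We may assume that $\sigma$ reaches $L$. On a subset of $[L/2,L]$ of measure at least $L/4$, we have $\mathcal K\lesssim W/L$. Suppose that $I\ge CW/L$ at $\sigma=L$, with $C$ large. Then $I^2\lesssim-dI/d\sigma$ on this subset, so $I\lesssim1/L$ at $\sigma=L$. In either case \eqref{G3} holds.
\end{proof}

\section{Blowup at a finite point}\label{S:4}
Let $u$ be normalized on $[0,t^*)$. By \eqref{A1}, $|\ell_\sigma|\le\frac1{100}$. Hence the half-lines
\[
\Omega_i(t)=[\sigma(t)+i\ell(t),\infty),\qquad1\le i\le30,
\]
decrease with $t$. By \eqref{A2}, $\|u(t)\|_{H^1(\Omega_1(t))}\lesssim1$.

\begin{lemma}\label{le:f}
If $t_1\le t_2$, then $|f(t_2)-f(t_1)|\lesssim(h(t_1)+\sigma(t_2)-\sigma(t_1))^{1/2}$.
\end{lemma}
\begin{proof}
Let $r=h(t_1)+\sigma(t_2)-\sigma(t_1)$. We may assume $r\le1$. By \eqref{A1}, $\ell\le h\lesssim r$ on $[t_1,t_2]$, so $t_2-t_1\lesssim r^5$. Let $\theta$ be a bump of integral $1$ and width $r$, placed at the left end of $\Omega_1(t_2)$. By \eqref{A2}, $|f(t_j)-(u(t_j),\theta)|\lesssim r^{1/2}$ for $j=1,2$. By \eqref{gkdv}, $|\frac d{dt}(u,\theta)|\lesssim r^{-3}$ on $[t_1,t_2]$.
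\end{proof}

Now assume that $u$ is normalized and that $X=\lim_{t\uparrow T}\sigma(t)$ is finite. Put $d=X-\sigma$. Since $\sigma_t\approx\lambda^{-2}\gtrsim\alpha^{-2}$, we have $T<\infty$ and $h\to0$. By \eqref{A1},
\[
h\lesssim d,\qquad\ell=o(d),\qquad T-t\lesssim d^5 .
\]
By Lemma~\ref{le:f} and \eqref{A2}, $f(t)$ and $u(t,X)$ have a common limit $f_*$. In the next lemma, constants may depend on $u$.

\begin{lemma}\label{le:ode}
Let $k\in\{0,\dots,5\}$ and $\kappa\in\R$. Assume that, along record times,
\[
f=-\kappa d^k+o(d^k)+O(h^{9/10}).
\]
Then $\kappa\ge0$. If $\kappa=0$, then $h=o(d^{k+1})$ along record times. If $\kappa>0$, then as $t\uparrow T$,
\[
h_\sigma\sim-\frac{\kappa d^k}{2m_0},\qquad h\sim\frac{\kappa d^{k+1}}{2m_0(k+1)} .
\]
\end{lemma}
\begin{proof}
Let $\underline h$ be the running minimum of $h$. For almost every $\sigma$, either $\underline h_\sigma=0$, or we are at a record time and $\underline h_\sigma=h_\sigma$. So \eqref{A3} and \eqref{A4} give $|\underline h_\sigma|\lesssim(|\kappa|+o(1))d^k+\underline h^{9/10}$. Integrate up to $X$ and use that $\underline h$ is monotone:
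\[
\underline h\lesssim(|\kappa|+o(1))d^{k+1}+d\,\underline h^{9/10},\qquad\text{hence}\qquad\underline h\lesssim(|\kappa|+o(1))d^{k+1}+d^{10}.
\]
Since $\frac9{10}(k+1)>k$, it follows that $h_\sigma=-\kappa d^k/(2m_0)+o(d^k)$ along record times.

Record times accumulate at $T$, and $h_\sigma\le0$ at positive record times. Thus $\kappa\ge0$. If $\kappa>0$, then $h_\sigma<0$ at every late record time. The set of record times is closed, so it then contains all times close to $T$.
\end{proof}

\begin{proposition}\label{pr:open}
A normalized solution has its data in $\cB$ if and only if $\sigma$ is bounded and $f_*<0$. The set $\cB$ is open, and its elements have the behavior stated in Theorem~\ref{th:1}.
\end{proposition}
\begin{proof}
Suppose that $\sigma$ is bounded and $\kappa=-f_*>0$. Lemma~\ref{le:ode} gives $h\sim\kappa d/(2m_0)$. Since $d_t\sim-h^{-4}$, we get $h^5\sim5\kappa(T-t)/(2m_0)$. By \eqref{A1}, $\|\e_y\|\to0$ and $\lambda\|u_x\|\to\|Q'\|$. So $u_0\in\cB$, with the stated behavior.

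Conversely, if $u_0\in\cB$, then $\lambda\approx(T-t)^{2/5}$. So $\sigma$ is bounded and $h\approx d$, and Lemma~\ref{le:ode} forces $f_*<0$.

The set $\cB$ is invariant under the flow and under scaling. Given $u_0\in\cB$, restart the solution at the last time where $\|u_x\|$ takes some large value, and rescale. We may thus assume that $u$ is normalized. Choose $t_1$ such that $f(t_1)<f_*/2$ and $h(t_1)$ is very small in terms of $|f_*|$ and $\alpha$. A solution $\tilde u$ with nearby data is normalized up to time $t_1$ and has the same two properties.

For $t\ge t_1$, as long as $\tilde h\le2\tilde h(t_1)$ and $\tilde\sigma-\tilde\sigma(t_1)\le\tilde h(t_1)^{1/2}$, the solution $\tilde u$ remains normalized. Then Lemma~\ref{le:f} and \eqref{A3} give $\tilde f\le f_*/4$ and $\tilde h_\sigma\le f_*/(16m_0)$. Since $\tilde h>0$, it follows that $\tilde\sigma-\tilde\sigma(t_1)\le16m_0\tilde h(t_1)/|f_*|$. Both conditions therefore persist. So $\tilde\sigma$ is bounded and $\tilde f_*<0$.
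\end{proof}

The rest of the article is mainly devoted to the following density statement.
\begin{proposition}\label{pr:main}
Let $\cU\subset\cM$ be a nonempty open set of data whose solutions are all normalized. Then $\cU\cap\cB\neq\emptyset$.
\end{proposition}
We fix $\bar u_0\in\cU\cap C_c^\infty$. Using the symmetries and shrinking $\cU$, we may assume that all elements of $\cU$ are close to $+Q$ up to scaling and translation, with $|\sigma(0)|\le1$.

\section{Stopping the soliton by an oscillating tail}\label{S:5}
Fix an integer $n\ge1+\int x_+(\bar u_0^2+(\bar u_0')^2)$. Fix $\theta\in C_c^\infty((0,1))$ with $\theta\ge0$ and $\|\theta\|=1$. For $L\ge n^2$, set
\[
\theta_j(x)=\theta\Big(\frac{2n}L(x-L)-j\Big),\qquad g_L=\frac nL\sum_{j=0}^{2n-1}(-1)^j\theta_j .
\]
The $\theta_j$ have disjoint supports in $[L,2L]$, and $(g_L,\theta_j)=(-1)^j/2$. Moreover
\[
\|g_L\|_{H^1}\lesssim nL^{-1/2},\qquad\int x_+g_L^2\lesssim n^2,\qquad\int x_+(g_L')^2\lesssim1 .
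\]
We fix $L$ so large that $\bar u_0+g_L\in\cU$ and $\bar u_0=0$ on $[L,\infty)$.

\begin{proposition}\label{pr:stop}
Let $g\in C_c^\infty$ satisfy $\int(1+x_+)(g^2+g_x^2)\le L^{-2}$ and $u_0=\bar u_0+g_L+g\in\cU$. Then $\sigma<3L$ on $[0,T)$, and $T\le L$.
\end{proposition}
\begin{proof}
Suppose that $\sigma$ reaches $3L$. We use localized versions of a functional from \cite{MM01,MM02b}. Let $\rho(y)=\int_{-\infty}^y\Lambda Q$, so that
\[
\rho(+\infty)=-2m_0,\qquad(\Lambda Q,\rho)=2m_0^2,\qquad(Q',\rho)=0 .
\]
Put $w(t,x)=\lambda^{-1/2}\e(t,y)$ with $y=(x-\sigma)/\lambda$, and
\[
J_j=\int w\,\rho(y)\,\theta_j(x)\,dx .
\]
By \eqref{eq2}, $w_t+(w_{xx}+w^5)_x=\lambda^{-7/2}S$. We differentiate $J_j$ with respect to $s$ and integrate by parts.

The terms in which $\rho$ is not differentiated and $S$ does not appear are
\[
\lambda^3\int\rho\,(w\theta_j'''+w^5\theta_j')\,dx .
\]
The sum over $j$ of their absolute values is $O(h\lambda n/L)$, since $\|w\|\lesssim1$ and $\int|w|^5\lesssim\lambda^{-3/2}$. All other terms are exponentially localized in $y$. In them, we discard the derivatives of $\theta_j$ and replace $\theta_j(x)$ by $\theta_j(\sigma)$, at a total cost $O(h\lambda n/L)$. What remains is
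\[
h\,\theta_j(\sigma)\big[-(\e,\cL\Lambda Q)+2m_0^2\mu_1+O(N^2)\big].
\]
Hence
\[
\sum_j\big|(J_j)_s-\theta_j(\sigma)(2hp+4m_0^2h_s)\big|\lesssim hD+h\lambda n/L .
\]

We integrate from $s=0$ until $\sigma=3L$. Up to errors whose sum over $j$ is $O(L^{-1/2})$, $J_j$ equals $-(-1)^jm_0$ initially and $0$ at the end. We may take $L\ge1/\alpha$. Since $h\lesssim\alpha^{1/2}$, integration by parts gives $\sum_j|\int\theta_j(\sigma)h_s\,ds|\lesssim\alpha^{1/2}n$. By \eqref{G2}, $\int h\cP_+\,ds\lesssim\alpha^{3/2}n$. Using \eqref{G1}, we obtain
\[
\sum_{j=0}^{2n-1}\Big|\int\theta_j(\sigma)h\lambda^2\Gamma\,ds-(-1)^j\frac{m_0}2\Big|\lesssim\alpha^{1/2}n .
\]

So, for at least $n/2$ even values of $j$, the $j$-th integral is at least $m_0/4$ and the next one is negative. Now $\int\theta_j(\sigma)h\lambda^2ds\lesssim\alpha^{3/2}L/n$. Thus, for each such $j$, the function $\Gamma$ decreases by at least $c\alpha^{-3/2}n/L$ between a time where $\sigma\in\operatorname{supp}\theta_j$ and a time where $\sigma\in\operatorname{supp}\theta_{j+1}$. These time intervals are disjoint. By \eqref{G1} and \eqref{G3},
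\[
\alpha^{-3/2}\frac{n^2}L\lesssim\int_{\sigma\ge L}D\,ds\lesssim\frac{n^2}L .
\]
This is impossible for small $\alpha$. Finally, $T\lesssim\alpha^2L$ because $\sigma_t\gtrsim\alpha^{-2}$.
\end{proof}

\section{Persistence of oscillations on the right}\label{S:6}
In this section, constants may depend on $\alpha$, $\bar u_0$ and $L$.

\subsection{Smoothing ahead of the soliton}
The kernel of $\partial_t+\partial_x^3$ is $K_\tau(x)=(3\tau)^{-1/3}\mathrm{Ai}(x/(3\tau)^{1/3})$. For bounded $\tau>0$, the standard bounds on the Airy function give
\begin{equation}\label{airy}
|K_\tau|\lesssim\tau^{-1/3},\quad|K_\tau'|\lesssim\tau^{-3/4}(1+x_-)^{1/4},\quad|K_\tau''|\lesssim\tau^{-5/4}(1+x_-)^{3/4}.
\end{equation}
For $x>0$ and all $j,m\ge0$, they also give $|K_\tau^{(j)}(x)|\le C_{j,m}x^{-j-1}(\tau/x^3)^m$.

Let $v_i(t)$ be the extension to $\R$ of $u(t)|_{\Omega_i(t)}$, obtained by a fixed reflection of high order followed by a cutoff. It vanishes at distance more than $1$ from $\Omega_i(t)$. The extension operator is bounded on Sobolev and H\"older spaces of order at most $10$.

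\begin{lemma}\label{le:kernel}
Let $u$ be normalized. Let $t'<t$, $x\in\Omega_{i+1}(t)$ and $x'\notin\Omega_i(t')$, and set $r=\sigma(t)-\sigma(t')+\ell(t)$. If $r\le4L$, then for all $j,m\ge0$,
\[
|K^{(j)}_{t-t'}(x-x')|\le C_{j,m}\,\frac{r^m}{x-x'} .
\]
Moreover, $\int_{t'}^t\|u^5-v_i^5\|_{L^1}\,dt''\lesssim r$.
\end{lemma}
\begin{proof}
Since $|\ell_\sigma|\le\frac1{100}$, we have $x-x'\ge r/2$, and $\ell\le r$ on $[t',t]$. As $\lambda^2\le\ell^{2+4\beta}$, it follows that $t-t'\lesssim r^{3+4\beta}$. This proves the first bound. The second follows from $\|u^5-v_i^5\|_{L^1}\lesssim\lambda^{-3/2}$ and $dt\approx\lambda^2d\sigma$.
\end{proof}

Let $u$ be as in Proposition~\ref{pr:stop}. Let $\varphi$ be nondecreasing, zero for $x\le3L+1$ and equal to $x^m$ for large $x$. Since $|u|\lesssim1$ on the support of $\varphi$,
\[
\frac d{dt}\int u^2\varphi\le\int u^2\varphi'''+\frac53\int u^6\varphi'\lesssim1+\int u^2\varphi .
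\]
Combining Gronwall's lemma with \eqref{A2}, we find
\begin{equation}\label{decay}
|u(t,x)|\le C_m(1+|x|)^{-m/4}\quad\text{on }\Omega_1(t),
\end{equation}
where $C_m$ depends on $u_0$ only through $\int x_+^mu_0^2$. Set $u_\lin(t)=K_t*u_0$ and $r_i=\frac16+\frac i3$. No $r_i$ is an integer.

\begin{lemma}\label{le:smooth}
Assume in addition that $\int x_+^2g^2\le1$. Then, uniformly in $g$, for $1\le i\le23$,
\[
\sup_{t<T}\|u-u_\lin\|_{C^{r_{i+1}}(\Omega_{i+1}(t))}\lesssim1+\sup_{t<T}\|u_\lin\|_{C^{r_i}(\R)} .
\]
\end{lemma}
\begin{proof}
By \eqref{A2}, $u$ is bounded in $C^{r_1}(\Omega_1(t))$. By induction, it is enough to bound the left-hand side by $1+\sup_t\|v_i\|_{C^{r_i}}$. Write
\[
u-u_\lin=-\int_0^tK'_{t-t'}*v_i^5\,dt'-\int_0^tK'_{t-t'}*(u^5-v_i^5)\,dt' .
\]
By Lemma~\ref{le:kernel}, all derivatives of the last term are bounded on $\Omega_{i+1}(t)$.

Split $v_i^5=\sum_{k\ge-3}\vartheta(x-k)v_i^5$ with a smooth partition of unity, where $\operatorname{supp}\vartheta\subset[-1,1]$. The tame product estimate and \eqref{decay} with $m=2$ give
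\[
\|\vartheta(\cdot-k)v_i^5\|_{C^{r_i}}\lesssim(1+|k|)^{-2}\|v_i\|_{C^{r_i}} .
\]
Consider convolution by $K_\tau'$, acting on functions supported in $[k-1,k+1]$ and followed by restriction to $[-1,\infty)$. By \eqref{airy}, it maps $C^r$ to $C^r$ with norm $O(\tau^{-3/4}(1+|k|)^{1/4})$. It maps $C^r$ to $C^{r+1}$ with norm $O(\tau^{-5/4}(1+|k|)^{3/4})$. By interpolation, it maps $C^{r_i}$ to $C^{r_i+1/3}$ with norm $O(\tau^{-11/12}(1+|k|)^{5/12})$. We conclude by integrating in $\tau$ and summing in $k$.
\end{proof}

\subsection{A solution with a zero of finite order}
\begin{proposition}\label{pr:order}
There are $u_0\in\cU\cap C_c^\infty$, $k\in\{0,\dots,5\}$ and $\kappa>0$ with the following properties. The position $\sigma$ is bounded, the function $u(t)$ is bounded in $C^8\cap H^4(\Omega_{24}(t))$, and $h_\sigma\sim-\kappa d^k/(2m_0)$. For $t$ close to $T$, $x\in\Omega_{24}(t)$ and $|x-X|\le1$,
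\begin{equation}\label{taylor}
u(t,x)=-\kappa(X-x)^k+O\big(|x-X|^{k+1}+T-t\big).
\end{equation}
\end{proposition}
\begin{proof}
Let $\vartheta\in C_c^\infty$ equal $1$ on $[-1,3L+1]$. For large $\xi$, take
\[
g(x)=\xi^{-7/2}\cos(\xi x)\,\vartheta(x/\xi^2).
\]
Then $\int(1+x_+^2)g^2+\int(1+x_+)g_x^2\lesssim\xi^{-1}$. So Proposition~\ref{pr:stop} and Lemma~\ref{le:smooth} apply to $u_0=\bar u_0+g_L+g$.

By the Fourier transform, $\|K_t*g\|_{C^r}\lesssim\xi^{r-7/2}$. Since $(\xi+\eta\xi^{-2})^3=\xi^3+3\eta+O(\xi^{-3}(1+|\eta|)^3)$, we also have, for $0\le t\le L$,
\[
\partial_x^j(K_t*g)=\xi^{-7/2}\operatorname{Re}\big[(i\xi)^je^{i(\xi x+\xi^3t)}\big]\vartheta(x/\xi^2+3t)+O(\xi^{j-13/2}).
\]
Hence, for large $\xi$, $|x|\le3L$ and $0\le t\le L$,
\[
\xi^{-1/2}|\partial_x^4u_\lin|+\xi^{-3/2}|\partial_x^5u_\lin|\ge\tfrac12 .
\]
Lemma~\ref{le:smooth} with $i=11$ and $i=14$ gives, on $\Omega_{24}(t)$,
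\[
|\partial_x^4(u-u_\lin)|\lesssim\xi^{1/3},\qquad|\partial_x^5(u-u_\lin)|\lesssim\xi^{4/3}.
\]
For $t$ close to $T$, we have $X\in\Omega_{24}(t)$. So we can fix $\xi$ such that $|\partial_x^4u(t,X)|+|\partial_x^5u(t,X)|\ge1$ for $t$ close to $T$. From now on, constants may depend on $\xi$.

By Lemma~\ref{le:smooth}, $u$ is bounded in $C^8(\Omega_{24}(t))$. Interpolation with \eqref{decay}, for large $m$, gives the bound in $H^4$. By \eqref{gkdv}, $\partial_x^ju(t,X)=c_j+O(T-t)$ for $j\le5$, and the $c_j$ do not all vanish. Let $k$ be the first index with $c_k\ne0$. Taylor's formula gives \eqref{taylor}, with $\kappa\neq0$.

We claim that $T-t=o(d^k)$ along record times. This is clear if $k=0$. If $k\ge1$, then $f_*=0$. So $h=o(d)$ at record times by Lemma~\ref{le:ode}, and $h_\sigma\le o(1)$ by \eqref{A3}. Thus, at record times, $\sup_{[t,T)}h=o(d)$ and $T-t=o(d^5)$, which proves the claim.

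Evaluate \eqref{taylor} at $x=\sigma+24\ell$ and use \eqref{A2}. This verifies the assumption of Lemma~\ref{le:ode}, which gives $\kappa>0$ and the behavior of $h_\sigma$.
\end{proof}

\section{Construction of generic blow-up solutions}\label{S:7}
Let $u$ be given by Proposition~\ref{pr:order}. If $k=0$, then $u_0\in\cB$ and Proposition~\ref{pr:main} is proved. We now assume $1\le k\le5$. By Lemma~\ref{le:ode},
\[
\lambda\sim c_*d^{2k+2},\qquad\mu_1\sim-(2k+2)\frac\lambda d,\qquad s\sim\frac d{(2k+1)\lambda},
\]
for some $c_*>0$. Hence, for large $s$,
\begin{equation}\label{reg}
-2/s\le\mu_1\le0,\qquad d\ge2s\lambda,\qquad Y^2=o(s).
\end{equation}

Let $0\le\vartheta\le1$ be smooth, supported in $[-\frac12,3]$ and equal to $1$ on $[-\frac14,2]$. For $t_1$ close to $T$, put $d_1=d(t_1)$. Let $\tilde u$ be the solution such that
\[
\tilde u(t_1)=u(t_1)+g,\qquad g(x)=-40\kappa\,d_1^k\,\vartheta\Big(\frac{x-X}{d_1}\Big).
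\]
As $t_1\uparrow T$, we have $\|g\|_{H^1}\to0$. Moreover, $u(t_1)$ is bounded in $H^1$ on the support of $g$. Therefore
\begin{equation}\label{ME}
M(\tilde u)\to M(u),\qquad E(\tilde u)\to E(u).
\end{equation}
We write $C_*$ for constants that may depend on $u$ but not on $t_1$.

\subsection{Backward estimate}
\begin{proposition}\label{pr:back}
For $t_1$ close to $T$, the solution $\tilde u$ exists on $[0,t_1]$. Moreover $\tilde u(0)\to u_0$ in $H^1$ as $t_1\uparrow T$.
\end{proposition}
\begin{proof}
We use the parameters of $u$ throughout. Let
\[
w=\tilde u-u,\qquad W(s,y)=\lambda^{1/2}w(t,\lambda y+\sigma),\qquad s_1=s(t_1),
\]
\[
q_0=(W,Q),\qquad q_1=(W,\Lambda Q),\qquad q_2=(W,y\Lambda Q).
\]
We fix a large $s_0=s(t_0)$, independent of $t_1$. We argue backwards from $s_1$ to $s_0$, under the bootstrap assumption $|q_0|\le\alpha^2$.

Write the conservation laws \eqref{cons} for $\e+W$, and use \eqref{ME}. The mass gives $\|\e+W\|\lesssim\alpha$. The energy and the Gagliardo--Nirenberg inequality then give $\|W\|_{H^1}\lesssim\alpha$. In particular, $\tilde u$ exists as long as the bootstrap holds.

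Both solutions are smooth, and $w(t_1)$ is compactly supported. So $e^{-cx}w(t)\in H^\infty$ for all $c>0$ and $t\le t_1$, by the weighted energy estimates of \cite{Kato}. This justifies the computations below. We have
\[
W_s=(\cL W)_y+\mu_1yW_y+R,\qquad R=\tfrac12\mu_1W+\mu_2W_y-(VW)_y,
\]
where $V=\int_0^15(Q+\e+\tau W)^4d\tau-5Q^4$ satisfies $\|V\|_{H^1}\lesssim\alpha$. We also set
\[
\varphi(x)=e^{X-x},\qquad\mathcal W=\int w^2\varphi,\qquad\mathcal D=\int(w_x^2+w^2)\varphi .
\]

\smallskip\noindent\emph{Step 1. Slow growth near the soliton.}
We use an exponential weight, in the spirit of \cite{PW}. Let $\eta\ll\delta_0$ be a small universal constant, let $\delta_1=\eta^6$, and assume $\alpha\le\eta^9$. Define $\phi(y)=\exp(-\int_0^y\delta)$, where the function $\delta$ is nondecreasing and satisfies
\[
\delta=\delta_1\ \text{ for }y\le1/\delta_1,\qquad\delta=\delta_0\ \text{ for }y\ge2/\delta_1,\qquad|\delta^{(j)}|\lesssim\delta_0\delta_1^j\ \text{ for }j=1,2 .
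\]
Then
\[
|\phi'''|\lesssim\delta_0^2|\phi'|,\qquad Q(|\phi'|+|\phi''|)\lesssim\delta_1\phi,\qquad|\phi-1|+|\phi'|\lesssim\delta_1e^{|y|/4}.
\]
From now on, $\|\cdot\|_j$ and $\cQ$ refer to this weight. By Lemma~\ref{le:Q}, $\|R\|_0\lesssim\alpha\|W\|_1$.

We apply \eqref{dQ}. The scaling term is $\mu_1\int y(W_y^2+W^2)|\phi'|$, and we estimate it with \eqref{reg}.
\begin{itemize}
\item The region $y<0$ gives a nonnegative contribution.
\item For $0\le y\le s/4$, we have $|\mu_1y|\le\frac12$. This region is absorbed by the first term of \eqref{dQ}.
\item For $y\ge s/4$ and $s$ large, $y|\phi'|\le e^{-\delta_0s/5}e^{-\lambda y}$. This region is bounded by $e^{-\delta_0s/5}\mathcal D$.
\end{itemize}
The term $\cQ(W,R)$ is absorbed using $|\phi'|\ge\delta_1\phi$. Thus
\begin{equation}\label{dQW}
\frac d{ds}\cQ(W)\ge-C\delta_1\|W\|_1^2-Ce^{-\delta_0s/5}\mathcal D .
\end{equation}

Write $W=W^\perp+\|\Lambda Q\|^{-2}(q_1\Lambda Q+q_2Q')$, so that $W^\perp\perp\Lambda Q,y\Lambda Q$ and $(W^\perp,Q)=q_0$. By Lemma~\ref{le:L}(i) and Lemma~\ref{le:Q},
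\[
\cQ(W)\ge c\|W^\perp\|_1^2-C\big(q_0^2+|q_0q_1|+\delta_1q_1^2+\delta_1q_2^2\big).
\]
Hence the functional
\[
\cZ=\cQ(W)+\eta^{-4}q_0^2+\eta^2q_1^2+\eta^4q_2^2
\]
satisfies
\[
\cZ\gtrsim\|W^\perp\|_1^2+\eta^{-4}q_0^2+\eta^2q_1^2+\eta^4q_2^2\gtrsim\eta^4\|W\|_1^2 .
\]
By Lemma~\ref{le:L}(i) and parity, up to errors $O(\alpha\|W\|_1)$,
\[
(q_0)_s=0,\qquad(q_1)_s=O(\|W^\perp\|_1),\qquad(q_2)_s=O(\|W^\perp\|_1+|q_1|).
\]
With \eqref{dQW}, this gives
\begin{equation}\label{dZ}
\cZ_s\ge-C_0\eta\,\cZ-Ce^{-\delta_0s/5}\mathcal D,
\end{equation}
where $C_0$ does not depend on $\eta$. We fix $\eta$ so that $\eta':=(C_0+1)\eta\le\delta_0/10$.

\smallskip\noindent\emph{Step 2. Estimate away from the soliton.}
Integrating by parts, we find
\[
\mathcal W_t\ge3\int w_x^2\varphi-\mathcal W-C\int\big(u^4w^2+w^6+|u_x||u|^3w^2+|u_x||w|^5\big)\varphi .
\]
On $\Omega_{24}(t)$, we have $|u|+|u_x|\le C_*$. So the integrand is at most $(Cw^6+C_*w^2)\varphi$ there. Moreover $\int w^6\varphi\lesssim\|w\|^4\mathcal D\lesssim\alpha^4\mathcal D$.

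Outside $\Omega_{24}(t)$, we have $y\le24Y^2$ and $\varphi\lesssim e^{CY^2}\phi$. We also have $|u|+|w|\lesssim\lambda^{-1/2}$ and $\|u_x\|\lesssim\lambda^{-1}$. By Sobolev's inequality, this region contributes $O(\lambda^{-3}e^{CY^2}\|W\|_1^2)$. Thus
\begin{equation}\label{dW}
\mathcal W_s\ge\lambda^3(\mathcal D-C_*\mathcal W)-C_*e^{CY^2}\cZ .
\end{equation}

\smallskip\noindent\emph{Step 3. Conclusion.}
Let $\mathcal G=\mathcal W+e^{\eta's}\cZ$. Recall that $Y^2=o(s)$ and that $\lambda$ decays like a power of $s$. So, for $s_0$ large, \eqref{dZ} and \eqref{dW} give
\[
\mathcal G_s\ge-C_*\lambda^3\mathcal G\quad\text{for }s\ge s_0 .
\]
Since $\int\lambda^3ds\le T$, it follows that $\mathcal G(s)\le C_*\mathcal G(s_1)$. By \eqref{reg}, $W(s_1)$ is supported in $y\ge s_1$. Hence
\[
\mathcal G(s_1)\le C_*\big(\|g\|^2+e^{(\eta'-\delta_0)s_1}\big)\to0\quad\text{as }t_1\uparrow T .
\]
This closes the bootstrap. It also shows that $\tilde u(t_0)\to u(t_0)$ in $L^2_{\rm loc}$, with $\tilde u(t_0)$ bounded in $H^1$.

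The convergence of the mass in \eqref{ME} gives strong convergence in $L^2$, and hence in $L^6$. The convergence of the energy then gives strong convergence in $H^1$. Finally, we use the continuity of the flow from time $t_0$ back to time $0$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{pr:main}}
For $t_1$ close to $T$, we have $\tilde u(0)\in\cU$ by Proposition~\ref{pr:back}. So $\tilde u$ is normalized. We mark its parameters with a tilde, and we show that $\tilde u(0)\in\cB$. Below, $o(\cdot)$ refers to the limit $t_1\uparrow T$.

Since $\|g\|\to0$, at time $t_1$ we have $\tilde\lambda=(1+o(1))\lambda$ and $\tilde\sigma=\sigma+o(\lambda)$. In particular, $\tilde\Omega_{25}(t_1)\subset\Omega_{24}(t_1)$. Consider the times $t\ge t_1$ up to which
\begin{equation}\label{BS2}
\tilde h\le2h(t_1),\qquad\tilde\sigma\le X+d_1 .
\end{equation}
For such times, $\tau=t-t_1\le C_*d_1^{4k+5}$.

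Let $x=\tilde\sigma(t)+26\tilde\ell(t)$. Let $v$ be the extension of $u(t_1)|_{\Omega_{24}(t_1)}$, and let $\tilde v(t')$ be the extension of $\tilde u(t')|_{\tilde\Omega_{25}(t')}$. Duhamel's formula and Lemma~\ref{le:kernel} give
\[
\tilde u(t,x)=K_\tau*(v+g)(x)-\int_{t_1}^tK_{t-t'}*\partial_x(\tilde v^5)(x)\,dt'+o(d_1^k).
\]
By \eqref{A2}, $\|\partial_x(\tilde v^5)\|_{L^1}\lesssim1$. So the integral is $O(\tau^{2/3})$, by \eqref{airy}. Moreover
\[
\|K_\tau*(v+g)-(v+g)\|_{L^\infty}\lesssim\tau\|v+g\|_{H^4}\le C_*\tau\big(1+d_1^{k-7/2}\big).
\]
Both quantities are $o(d_1^k)$, and so are $\tilde\ell^{1/2}$, $\tilde h^{9/10}$ and $T-t_1$. Therefore \eqref{A2}, \eqref{A3} and \eqref{taylor} yield
\[
\tilde f(t)=-\kappa(X-x)^k+g(x)+o(d_1^k),\qquad2m_0\tilde h_\sigma\le\tilde f+o(d_1^k).
\]

We have $x=\tilde\sigma+o(d_1)\in[X-2d_1,X+2d_1]$. The function $-\kappa(X-x)^k+g(x)$ is at most $-\kappa(d_1/4)^k$ on this interval, and at most $-8\kappa d_1^k$ on $[X,X+2d_1]$. Hence $\tilde h$ decreases. If $\tilde\sigma$ crossed $[X,X+d_1]$, then $\tilde h$ would decrease by at least $7\kappa d_1^{k+1}/(2m_0)$, which exceeds $\tilde h(t_1)$.

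So \eqref{BS2} holds on the whole lifespan of $\tilde u$. Thus $\tilde\sigma$ is bounded and $\tilde f_*<0$. By Proposition~\ref{pr:open}, $\tilde u(0)\in\cU\cap\cB$.\qed

\subsection{Proof of Theorem~\ref{th:1} and Corollary~\ref{cor}}
The openness of $\cB$ and the description of its elements are in Proposition~\ref{pr:open}. For rational $t_0\ge0$, define
\[
\mathcal F_{t_0}=\big\{u_0\in\cM:\ T>t_0\ \text{ and }\ 4E(u_0)\le\alpha^2\|u_x(t)\|^2\ \text{ for all }t\in[t_0,T)\big\}.
\]
We claim that $\mathcal F_{t_0}\setminus\cB$ is nowhere dense. By continuous dependence, this set is relatively closed in the open set $\{u_0\in\cM:T>t_0\}$. It therefore suffices to show that it contains no nonempty open set $\mathcal V$.

Suppose that it does. Shrinking $\mathcal V$, we may assume that $E$ has a constant sign on $\mathcal V$ and varies by less than a factor $2$. Let
\[
\nu=\inf\{\|u_x(t)\|:\ u_0\in\mathcal V,\ t_0\le t<T\}.
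\]
If $E>0$ on $\mathcal V$, then $2E\le\alpha^2\nu^2$. If $E<0$ on $\mathcal V$, then $\nu>0$ by the Gagliardo--Nirenberg inequality. Rescale so that $\nu=5/(4\alpha)$. In both cases, $E<1$ on $\mathcal V$.

Pick $u_0\in\mathcal V$ and $t_1\in[t_0,T)$ with $\|u_x(t_1)\|<2/\alpha$. The flow at time $t_1$ maps a small neighborhood of $u_0$ onto an open set of data whose solutions are normalized. This set does not meet $\cB$, which contradicts Proposition~\ref{pr:main}. The claim is proved.

It follows that $\bigcup_{t_0}\mathcal F_{t_0}\setminus\cB$ is meager. If $u_0\in\cM$ lies in no $\mathcal F_{t_0}$, then $\alpha^2\|u_x(t_n)\|^2<4E(u_0)$ along a sequence $t_n\uparrow T$. Hence $E(u_0)>0$ and $T=\infty$, which is case (b). This proves Theorem~\ref{th:1} and Corollary~\ref{cor}(ii).

Negative energy data in $\cM$ belong to $\mathcal F_0$. So do the data in Corollary~\ref{cor}(iii) if $\delta=c\alpha^2$ with $c$ small, because $E(Q)=0$. Since $\cB$ is open and $\mathcal F_0\setminus\cB$ is nowhere dense, (i) and (iii) follow.\qed

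\end{document}
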